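\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,noend,boxed,noline]{algorithm2e}
\usepackage{hyperref}
\DontPrintSemicolon
\SetKwProg{Pro}{Procedure}{}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Optimal Sparsifiers for First-Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-passage percolation with exponential edge lengths is a basic model for the
spread of an infection or a rumour through a weighted network. Experiments
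suggest that most edges of a dense network can be discarded without much
changing the distribution of arrival times [Mercier-Scarpino-Moore, PLoS
Comput.\ Biol.\ '22]. Cuts and Laplacian quadratic forms can always be preserved
with $O(n\eps^{-2})$ edges [Batson-Spielman-Srivastava, STOC '09], but a spectral
sparsifier may distort arrival times by a polynomial factor.

We determine, up to a constant factor, how many edges it takes to preserve the
passage times between all pairs of vertices:
\begin{enumerate}
\item Every weighted graph has a reweighted subgraph with $O(n\eps^{-2}\log^2 n)$
edges that preserves the law of every passage time up to relative Wasserstein
error $\eps$. It can be found in $O(m\log^3 n)$ expected time.
\item Some graphs need $\Omega(n\eps^{-2}\log^2 n)$ edges, for every $\eps$ between
$n^{-\Omega(1)}$ and a small constant, even if the sparsifier may use new edges and
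vertices. For a small constant $\eps$, preserving the expected passage times alone
already takes $\Omega(n\log^2 n)$ edges.
\end{enumerate}
\end{abstract}

\section{Introduction}

A sparsifier replaces a graph $G=(V,E,w)$ by a graph with far fewer edges that
gives nearly the same answers to some family of queries. The number of edges
needed depends heavily on the queries. For cuts \cite{BK96} and Laplacian
quadratic forms \cite{ST11}, sampling gives $O(n\eps^{-2}\log n)$ edges
\cite{SS11}, and the logarithm can be removed \cite{BSS12}. For shortest-path
distances, any stretch below $3$ may require $\Omega(n^2)$ edges, as the complete
bipartite graph shows.

Here the queries are about a random process. Suppose that an infection starts at
a vertex $u$, crosses each edge $e$ at rate $w_e$, and is never cured. This is the
SI epidemic. Equivalently, give each edge an independent exponential length of
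rate $w_e$. The time at which $v$ is infected is then the shortest-path distance
$T_G(u,v)$, called the \emph{passage time}. We write $\mu_G(u,v)=\E\,T_G(u,v)$.

Simulating epidemics on dense contact networks is expensive, and so these networks
are often sparsified first. Mercier, Scarpino and Moore \cite{MSM22} compared
several ways of doing so on a large mobility network, for an epidemic with
recovery. They measured error by the Wasserstein distance $W_1$ between arrival
time distributions, and found that sampling by effective resistances did best.
They left open the general problem of identifying the edges that matter to a
spreading process. We use a scale-free, worst-case version of their error measure.

\begin{definition}\label{def:sparsifier}
A weighted graph $H$ whose vertex set contains $V$ is an \emph{$\eps$-passage
sparsifier} of $G$ if
\[
 W_1\big(T_H(u,v),\,T_G(u,v)\big)\le\eps\,\mu_G(u,v)\qquad\text{for all }u,v\in V.
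\]
In particular, $(1-\eps)\mu_G(u,v)\le\mu_H(u,v)\le(1+\eps)\mu_G(u,v)$.
\end{definition}

Spectral approximation does not imply this guarantee. Join $u$ and $v$ by an edge
and by about $n^{2/3}$ disjoint paths with about $n^{1/3}$ edges each, all of rate
$1$. The direct edge has effective resistance $O(n^{-1/3})$, so deleting it gives a
$(1\pm O(n^{-1/3}))$-spectral approximation. Yet the deletion raises $\mu_G(u,v)$
from at most $1$ to $\Omega(n^{1/3})$, by Fact~\ref{fact:path} below. Many long
paths carry a large current, but none of them is fast. This leaves the following
question:
\begin{quote}
How many edges does it take to preserve all passage times, and how should they be
chosen?
\end{quote}

We answer both parts. Our first result is that it suffices to sample each edge
$e=\{x,y\}$ with probability proportional to $w_e\,\mu_G(x,y)$.

\begin{theorem}\label{thm:upper}
There is an algorithm that, given a connected graph $G$ with arbitrary positive
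weights and $\eps\in(0,1/2)$, runs in $O(m\log^3 n)$ expected time and returns a
reweighted subgraph of $G$ that with high probability is an $\eps$-passage
sparsifier with $O(n\eps^{-2}\log^2 n)$ edges.
\end{theorem}

One logarithm comes from the sum of the sampling scores and the other from a
union bound. For spectral sparsifiers the logarithm lost by sampling can be
recovered by choosing the edges more carefully, and one might expect the same
here. Our second result is that neither logarithm can be removed.

\begin{theorem}[Informal]\label{thm:lowerinformal}
For $\eps$ between $n^{-\Omega(1)}$ and a small constant, there is an $n$-vertex graph
all of whose $\eps$-passage sparsifiers have $\Omega(n\eps^{-2}\log^2 n)$ edges. For a
small constant $\eps$, this holds even if only the means $\mu_G(u,v)$ have to be
preserved.
\end{theorem}

Thus the optimal size is $\Theta(n\eps^{-2}\log^2 n)$. Our upper bound is for the
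process without recovery, and we make no claim about upper bounds for other
epidemic models.

\subsection{Related works}

\paragraph{Sparsification.}
The closest classical notion is the resistance sparsifier \cite{DKW15}, which
preserves the effective resistance between every pair of vertices. Such
sparsifiers exist with $O(n\eps^{-2})$ edges \cite{BSS12}, and with
$n\eps^{-1}\log^{O(1)}n$ edges \cite{CGPSSW18}. Our sampling rule has the same form
as that of Spielman and Srivastava \cite{SS11}, with mean passage time in place of
effective resistance. Analyzing a gradual sparsification as one martingale, stopped
if the approximation ever becomes poor, is an idea of Kyng, Pachocki, Peng and
Sachdeva \cite{KPPS17}. Their martingale is linear in the edge weights. Passage
times are not, so we also have to control a drift.

\paragraph{Preserving dynamics.}
Besides \cite{MSM22}, experimental work on spreading processes has studied
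sparsifiers built from shortest-path backbones \cite{PCR26}. Steier \cite{Ste26}
bounds the effect of spectral sparsification on the mean-field epidemic threshold.
Fitz-Gibbon et al.\ \cite{FJZBM26} design sparsifiers for linear diffusion and
test them on coupled oscillators. We know of no published worst-case guarantee for
arrival times.

\paragraph{First-passage percolation.}
Lyons, Pemantle and Peres \cite{LPP99} proved that $\mu_G(u,v)$ is at least the
effective resistance between $u$ and $v$. Hence our scores dominate leverage
scores. Once the random lengths have been drawn, the edges that lie on shortest
paths form the essential subgraph \cite{McG95}. Frieze and Pegden \cite{FP22}
showed that it has about $\frac12n\ln n$ edges for a class of graphs with good
degree and expansion properties. The essential subgraph is different in each run
of the process. A passage sparsifier is chosen once, and its lengths are drawn
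afresh in every run.

\subsection{Technical overview}

The score $w_e\mu_G(x,y)$ is the probability that $e$ is the shortest path between
its endpoints. In Section~\ref{sec:scores} we bound the sum of the scores by
$2n\ln n$, using a gossip process in which every vertex keeps the smallest label it
has heard. Simulating this process also estimates all the scores at once.

The main step of the upper bound, in Section~\ref{sec:sampling}, is to show that
oversampling by a factor $O(\eps^{-2}\log n)$ is enough. We lower the oversampling
factor $s$ continuously, so that edges disappear one at a time while the survivors
get heavier. Each deletion changes the law of a passage time by a relative amount
$O(1/s)$. The effects of all possible deletions add up to $O(1)$, because to first
order they add up to the length of the shortest path. So the variance accumulated
at level $s$ is $O(1/s)$, and the last level dominates. We measure the fluctuations
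in a weighted $L^2$ norm, which avoids a union bound over times, and we measure the
drift in $L^1$.

The lower bound in Section~\ref{sec:lower} is an encoding argument. Each of
$\Omega(n)$ source vertices has $\Theta(\log n)$ bundles of edges. A bundle has
$k=\Theta(\eps^{-2}\log n)$ edges of total rate $1$, and its endpoints encode
$\Theta(k\log n)$ bits. The passage time from the source to a suitable target reveals
roughly how many of these endpoints lie in a given test set, and polynomially many
tests determine the bundle. The other bundles spread the infection too, but in
constant time they reach only a small power of $n$ vertices, which is too few to
disturb the test. The passage times therefore store $\Omega(n\eps^{-2}\log^3n)$ bits,
while an edge of a sparsifier stores only $O(\log n)$.

\section{Preliminaries}

\paragraph{General notation.}
The input graph is undirected and connected, with $n\ge2$ vertices and $m$ edges.
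An event holds with high probability if it fails with probability $O(n^{-c})$,
where the constant $c$ can be made as large as desired. Running times count
arithmetic operations on reals and draws of uniform or exponential variables. We
write $a_+=\max\{a,0\}$, and $w(A,B)$ for the total weight between disjoint vertex
sets. For nonnegative random variables,
\[
 W_1(X,Y)=\int_0^\infty\big|\PP[X>t]-\PP[Y>t]\big|\,dt .
\]
This quantity bounds $|\E\min\{X,t\}-\E\min\{Y,t\}|$ for every $t\le\infty$.

\paragraph{Passage times.}
We use the words weight and rate interchangeably. The length of $e$ is $\xi_e$, an
exponential variable of mean $1/w_e$. Edges of weight zero are absent. Parallel
edges can be merged by adding their rates, so we may assume $m\le n^2$. Shortest
paths are almost surely unique. We write $T_w$ and $\mu_w$ when the weights vary,
and $\mu_G(e)=\mu_G(x,y)$ for $e=\{x,y\}$.

\begin{fact}\label{fact:path}
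A path whose edges have rates $r_1,\dots,r_\ell$ has length at most $t$ with
probability at most $r_1\cdots r_\ell\,t^\ell/\ell!$.
\end{fact}

Indeed, the joint density of the lengths is at most $r_1\cdots r_\ell$, and the event
is a simplex of volume $t^\ell/\ell!$. The next lemma collects standard consequences
of the ``new better than used'' property \cite{BP75}.

\begin{lemma}\label{lem:tail}
Let $T$ be the passage time between distinct vertices $u,v$ of a connected graph,
and let $\mu=\E T$. Then $\E T^2\le2\mu^2$, and for all $t\ge0$,
\[
 \E(T-t)_+\le\mu e^{-t/\mu},\qquad \PP[T>t]\le e^{1-t/\mu},\qquad \PP[T\le t]\le t/\mu .
\]
\end{lemma}
\begin{proof}
Condition on the spread from $u$ up to time $t$, and suppose that $v$ has not been
reached. By memorylessness, the remaining time is distributed as the distance from
the infected set to $v$ under fresh lengths. That set contains $u$. So
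$f(t)=\E(T-t)_+$ satisfies $f(t)\le\mu\PP[T>t]=-\mu f'(t)$, which gives
$f(t)\le\mu e^{-t/\mu}$. The other claims follow from $\E T^2=2\int_0^\infty f$, from
$\mu\PP[T>t]\le f(t-\mu)$ for $t\ge\mu$, and from $\mu\le t+f(t)\le t+\mu\PP[T>t]$.
\end{proof}

\paragraph{Martingales.}
We need a continuous-time form of an inequality of Pinelis \cite{Pin94}, and we
include his short argument.

\begin{lemma}\label{lem:pinelis}
Let $N_e$ be finitely many counting processes with predictable intensities
$a_e\in\{0,1\}$, such that each jumps at most once and no two jump together. Let $h_e$
be predictable processes in a separable Hilbert space, and set
\[
 M_\tau=\sum_e\int_0^\tau h_e(\rho)\,\big(dN_e(\rho)-a_e(\rho)\,d\rho\big).
\]
Suppose that always $\|h_e\|\le b$ and $\int\sum_ea_e\|h_e\|^2\,d\rho\le\sigma^2$. Then for
$0<x\le4\sigma^2/b$,
\[
 \PP\Big[\sup_\tau\|M_\tau\|\ge x\Big]\le2\exp\big(-x^2/(8\sigma^2)\big).
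\]
\end{lemma}
\begin{proof}
Let $\alpha=x/(4\sigma^2)\le1/b$ and $\psi(z)=\cosh(\alpha\|z\|)$. The function $\psi$ is
smooth, and its second derivative in direction $h$ is at most $\alpha^2\|h\|^2\psi(z)$.
Moving $z$ by at most $b$ changes $\psi$ by a factor of at most $e$. So for $\|h\|\le b$,
\[
 \psi(z+h)-\psi(z)-\langle\nabla\psi(z),h\rangle\le2\alpha^2\|h\|^2\psi(z).
\]
The drift of $\psi(M_\tau)$ is the sum of the left side over the $h_e$ with $a_e=1$.
Hence $\psi(M_\tau)\exp(-2\alpha^2\int_0^\tau\sum_ea_e\|h_e\|^2d\rho)$ is a nonnegative
supermartingale starting at $1$. The maximal inequality bounds the probability by
$2\exp(-\alpha x+2\alpha^2\sigma^2)$.
\end{proof}

\section{Sampling scores via gossip}\label{sec:scores}

In this section we bound the sum of the scores $w_e\mu_G(e)$ and compute
overestimates of them. Both tasks use the following process, which combines the
least-element lists of Cohen \cite{Coh97} with the propagation of minima by gossip
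\cite{MS08}.

\begin{definition}
In the \emph{gossip process}, the vertices start with the labels $1,\dots,n$ in
uniformly random order. For each edge $e=\{x,y\}$, the ordered pairs $(x,y)$ and
$(y,x)$ have independent Poisson clocks of rate $w_e$. When $(x,y)$ rings, $y$ takes
the smaller of the two current labels. We let $\Lambda_e$ be the total time during
which the endpoints of $e$ have different labels.
\end{definition}

Let $I_t(y)$ consist of $y$ and of all vertices from which a chain of rings, in
increasing order of time within $[0,t]$, leads to $y$. The label of $y$ at time $t$
is the smallest initial label in $I_t(y)$.

\begin{lemma}\label{lem:changes}
Each vertex changes its label at most $\ln n$ times in expectation, and
$\E\sum_ew_e\Lambda_e\le n\ln n$.
\end{lemma}
\begin{proof}
Condition on the clocks. The set $I_t(y)$ grows through sizes
$1=k_0<k_1<\dots\le n$. At the $j$th step its smallest label changes with probability
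$1-k_{j-1}/k_j\le\ln(k_j/k_{j-1})$, and these terms sum to at most $\ln n$.

If the endpoints of an edge disagree, then exactly one of its two clocks would
change a label. So labels change at a total rate equal to the weight of the
disagreeing edges. Hence $\E\sum_ew_e\Lambda_e$ is the expected number of changes.
\end{proof}

We now relate agreement of labels to passage times by reversing time.

\begin{lemma}\label{lem:dual}
Distinct vertices $x,y$ have the same label at time $t$ with probability at most
$\PP[T_G(x,y)\le2t]$.
\end{lemma}
\begin{proof}
Equal labels imply that $I_t(x)$ and $I_t(y)$ intersect. For $0\le\rho\le t$, let
$A_\rho$ and $B_\rho$ be the sets of vertices from which $x$ and $y$, respectively, can
be reached by rings in $[t-\rho,t]$. Until these sets meet, $(A_\rho,B_\rho)$ is a Markov
chain started at $(\{x\},\{y\})$. A vertex $z\notin A\cup B$ joins $A$ at rate $w(z,A)$
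and joins $B$ at rate $w(z,B)$, and the sets meet at rate $2w(A,B)$.

Now view each edge $e$ as an interval of length $\xi_e$, and let two fluids spread at
unit speed from $x$ and from $y$. They first touch at time $T_G(x,y)/2$. Before that,
let $A$ and $B$ be the sets of vertices they have reached. An edge from $A\cup B$ to a
dry vertex is consumed at speed $1$, and an edge between $A$ and $B$ at speed $2$. By
memorylessness, this is the same Markov chain with the same meeting rate. So
$I_t(x)=A_t$ and $I_t(y)=B_t$ intersect with probability $\PP[T_G(x,y)/2\le t]$.
\end{proof}

Integrating Lemma~\ref{lem:dual} over $t$ gives $\E\Lambda_e\ge\mu_G(e)/2$. Together with
Lemma~\ref{lem:changes}, this shows that
\[
 \sum_ew_e\,\mu_G(e)\le2n\ln n .
\]
Algorithm~\ref{alg:estimate} turns the argument into an estimator.

\begin{algorithm}[ht]
\caption{Overestimating mean passage times}\label{alg:estimate}
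\Pro{\textsc{EstimateTimes}$(G)$}{
 Run the gossip process $\Theta(\log n)$ times independently, each time until all
 labels agree.\;
 For each edge $e$, let $\theta_e$ be $32$ times the average of $\Lambda_e$ over the runs.\;
 If $\sum_ew_e\theta_e>64\,n\ln n$, start again. Otherwise return $\theta$.\;
}
\end{algorithm}

\begin{lemma}\label{lem:estimate}
\textsc{EstimateTimes} runs in $O(m\log^3n)$ expected time. Its output satisfies
$\sum_ew_e\theta_e\le64\,n\ln n$, and with high probability $\theta_e\ge\mu_G(e)$ for all $e$.
\end{lemma}
\begin{proof}
Fix $e$ and let $\mu=\mu_G(e)$. By Lemmas~\ref{lem:dual} and~\ref{lem:tail}, the
endpoints of $e$ agree at time $t$ with probability at most $2t/\mu$. So the expected
amount of time in $[0,\mu/8]$ during which they agree is at most $\mu/64$. By Markov's
inequality, $\Lambda_e\ge\mu/16$ with probability at least $3/4$. By a Chernoff bound,
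with high probability this happens for every edge in at least half of the runs, and
then $\theta_e\ge\mu$. By Lemma~\ref{lem:changes}, an attempt is accepted with
probability at least $1/2$. So there are at most two attempts in expectation, and
conditioning on acceptance at most doubles the failure probability.

To simulate a run, keep a priority queue with one exponential clock for each
disagreeing edge. When a vertex changes its label, update the clocks and the totals
$\Lambda_e$ of its incident edges. By Lemma~\ref{lem:changes}, a run takes $O(m\log n)$
queue operations in expectation.
\end{proof}

\section{Sparsification via continuous sampling}\label{sec:sampling}

We now analyze Algorithm~\ref{alg:sample}, in which $C$ is a sufficiently large
constant. Throughout this section we fix numbers $\theta_e\ge\mu_G(e)$.

\begin{algorithm}[ht]
\caption{Sampling by mean passage times}\label{alg:sample}
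\Pro{\textsc{Sample}$(G,\theta,\eps)$}{
 $\lambda\gets C\eps^{-2}\ln n$.\;
 Keep each edge $e$ independently with probability $p_e=\min\{1,\lambda w_e\theta_e\}$.\;
 Return the graph $H$ of kept edges, with weights $w_e/p_e$.\;
}
\end{algorithm}

We start with the effect of a single edge. Fix distinct vertices $u,v$ and a weight
vector $\omega$ with connected support. Let $S_\omega(t)=\PP[T_\omega(u,v)>t]$. For an edge
$e=\{x,y\}$ in the support, let $\omega-e$ denote the weights with $e$ deleted, and define
\[
 \delta_e(t)=S_{\omega-e}(t)-S_\omega(t),\qquad
 \gamma_e(t)=-\omega_e\,\frac{\partial S_\omega(t)}{\partial\omega_e}.
\]
Thus $\delta_e$ is the effect of deleting $e$, and $\gamma_e$ is its linear approximation.
Let $T'$ denote distances without $e$, and put
\[
 \Delta=\min\{T'(u,x)+T'(y,v),\ T'(u,y)+T'(x,v)\},\qquad
 z_t=\omega_e\,(t-\Delta)_+\,\one[T'(u,v)>t].
\]

\begin{lemma}\label{lem:oneedge}
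We have $\delta_e(t)=\E[1-e^{-z_t}]$ and $\gamma_e(t)=\E[z_te^{-z_t}]$, and
\[
 z_t\le\omega_e\,T'(x,y)\,\one[T'(u,v)>t].
\]
Moreover, $\sum_e\int_0^\infty\gamma_e(t)\,dt=\mu_\omega(u,v)$, where the sum is over the
support of $\omega$.
\end{lemma}
\begin{proof}
A shortest path uses $e$ at most once, so $T_\omega(u,v)=\min\{T'(u,v),\Delta+\xi_e\}$.
Averaging over $\xi_e$ gives
\[
 S_\omega(t)=\E\big[\one[T'(u,v)>t]\,e^{-\omega_e(t-\Delta)_+}\big],
\]
and both formulas follow. The bound on $z_t$ follows from the triangle inequality
$T'(u,v)\le\Delta+T'(x,y)$. Finally, substituting $\xi=t-\Delta$ shows that
\[
 \int_0^\infty\gamma_e(t)\,dt=\E\big[\xi_e\,\one[\Delta+\xi_e<T'(u,v)]\big].
\]
This is the expected contribution of $e$ to the length of the shortest $u$--$v$ path.
Summing over $e$ gives $\mu_\omega(u,v)$.
\end{proof}

Call $\omega$ \emph{good} if $\mu_\omega(a,b)\le2\mu_G(a,b)$ for all vertices $a,b$. The next
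lemma shows that, for good weights, light edges have small and nearly linear
effects.

\begin{lemma}\label{lem:light}
Let $\omega$ be good, let $s\ge100\ln n$, and let $F$ be a set of edges with
$\omega_e=1/(s\theta_e)$. Write $\mu=\mu_G(u,v)$. Then
\begin{enumerate}
\item $0\le\gamma_e(t)\le\delta_e(t)\le(12/s)\,e^{-t/(8\mu)}$ for all $e\in F$ and $t\ge0$;
\item $\sum_{e\in F}\|\delta_e-\gamma_e\|_1=O(\mu\log n/s)$;
\item $\sum_{e\in F}\|\delta_e\|_1=O(\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $e=\{x,y\}\in F$ and let $X=T'(x,y)/\theta_e$. We have
$T_\omega(x,y)=\min\{T'(x,y),\xi_e\}$ and $\mu_\omega(x,y)\le2\theta_e$. So Lemma~\ref{lem:tail}
gives
\begin{equation}\label{eq:X}
 \PP[X>a]=e^{a/s}\,\PP[T_\omega(x,y)>a\theta_e]\le e^{1+a/s-a/2}\le e^{1-a/3}.
\end{equation}
In particular $\E X^2\le18e<49$ and $\E X^4=O(1)$. Also, $\omega-e$ has connected support,
so $\mu'=\E T'(u,v)$ is finite. By Lemma~\ref{lem:oneedge},
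\begin{equation}\label{eq:z}
 z_t\le(X/s)\,\one[T'(u,v)>t].
\end{equation}
Cauchy--Schwarz and Lemma~\ref{lem:tail} now give
\[
 \delta_e(t)\le\E z_t\le\frac7s\,\PP[T'(u,v)>t]^{1/2}\le\frac{12}s\,e^{-t/(2\mu')}.
\]
Integrating over $t$, we get $\mu'-\mu_\omega(u,v)\le24\mu'/s\le\mu'/2$. Therefore
$\mu'\le2\mu_\omega(u,v)\le4\mu$. Since $ze^{-z}\le1-e^{-z}$, the first claim follows.

For the second claim, we use $1-e^{-z}-ze^{-z}\le z(1-e^{-z})$ and split according to
whether $X\le K$, where $K=30\ln n$. By \eqref{eq:z},
\[
 \|\delta_e-\gamma_e\|_1\le\frac Ks\,\|\delta_e\|_1+\frac1s\,\E\big[X\,T'(u,v)\,\one[X>K]\big].
\]
By H\"older's inequality, \eqref{eq:X} and Lemma~\ref{lem:tail}, the last expectation
is at most
\[
 (\E X^4)^{1/4}\,\big(\E T'(u,v)^2\big)^{1/2}\,\PP[X>K]^{1/4}=O(\mu n^{-5/2}).
\]
Let $R=\sum_{e\in F}\|\delta_e-\gamma_e\|_1$. Lemma~\ref{lem:oneedge} gives
$\sum_{e\in F}\|\delta_e\|_1\le2\mu+R$. Summing over the at most $n^2$ edges of $F$,
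\[
 R\le(K/s)(2\mu+R)+O(\mu/s).
\]
As $K/s\le1/2$, we get $R=O(K\mu/s)$, which proves the second and third claims.
\end{proof}

With these bounds we can follow the whole sampling process.

\begin{theorem}\label{thm:sample}
If $\theta_e\ge\mu_G(e)$ for all $e$ and $\eps\in(0,1/2)$, then with high probability
\textsc{Sample}$(G,\theta,\eps)$ returns an $\eps$-passage sparsifier of $G$.
\end{theorem}
\begin{proof}
Let $s_0=\max\{\lambda,\max_e1/(w_e\theta_e)\}$ and $\tau_1=\ln(s_0/\lambda)$. For
$\tau\in[0,\tau_1]$ put $s=s(\tau)=s_0e^{-\tau}$ and $p_e(\tau)=\min\{1,sw_e\theta_e\}$. Draw
independent uniform variables $U_e\in(0,1)$ and set
\[
 w^\tau_e=\frac{w_e}{p_e(\tau)}\,\one[U_e<p_e(\tau)].
\]
Then $w^0=w$, and $w^{\tau_1}$ is distributed as the output. Call $e$ \emph{active} at
time $\tau$ if $U_e<p_e(\tau)<1$. An active edge has weight $1/(s\theta_e)$. Its weight
satisfies $dw^\tau_e/d\tau=w^\tau_e$, and it is deleted at rate $1$. The weights of the
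other edges do not change.

Let $\tau^*$ be the infimum of the times at which $w^\tau$ is not good, or $\tau_1$ if there
are none. Mean passage times are continuous in the positive weights, so the left
limit $w^{\tau-}$ is good for every $0<\tau\le\tau^*$. Hence Lemma~\ref{lem:light} applies to
these weights, with $F$ the set of active edges.

Fix distinct $u,v$ and let $\mu=\mu_G(u,v)$. Between deletions, $S_{w^\tau}$ has derivative
$-\sum_{e\text{ active}}\gamma_e$ in $\tau$. When $e$ is deleted, it jumps by $\delta_e$. Here
$\gamma_e$ and $\delta_e$ are evaluated at $w^{\tau-}$. So for $\tau\le\tau^*$,
\begin{equation}\label{eq:decomp}
 S_{w^\tau}-S_w=M_\tau+\int_0^\tau\sum_{e\text{ active}}(\delta_e-\gamma_e)\,d\rho ,
\end{equation}
where $M$ is the process of Lemma~\ref{lem:pinelis}, with $h_e=\delta_e$ for active edges
up to time $\tau^*$ and $h_e=0$ otherwise.

Since $\int_0^{\tau_1}d\tau/s(\tau)\le1/\lambda$, the second part of Lemma~\ref{lem:light} bounds
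the $L^1$ norm of the integral in \eqref{eq:decomp} by $O(\mu\log n/\lambda)\le\eps\mu/2$.

For the martingale we use the Hilbert norm
\[
 \|h\|_*^2=\frac1\mu\int_0^\infty h(t)^2\,e^{t/(8\mu)}\,dt .
\]
Cauchy--Schwarz gives $\|h\|_1\le\sqrt8\,\mu\|h\|_*$. By the first part of
Lemma~\ref{lem:light},
\[
 \|\delta_e\|_*^2\le\frac{12}{s\mu}\,\|\delta_e\|_1\le8\Big(\frac{12}s\Big)^2 .
\]
So every jump has norm at most $34/\lambda$, and the third part of the lemma gives
$\sum_{e\text{ active}}\|\delta_e\|_*^2=O(1/s)$. Thus Lemma~\ref{lem:pinelis} applies with
$b=34/\lambda$, $\sigma^2=C_1/\lambda$ and $x=\eps/6$, where $C_1\ge34$ is an absolute constant. It
shows that $\sup_\tau\|M_\tau\|_1\le\eps\mu/2$, except with probability
$2\exp(-\Omega(\eps^2\lambda))=2n^{-\Omega(C)}$.

By a union bound, with high probability
$\|S_{w^{\tau^*}}-S_w\|_1\le\eps\mu_G(u,v)$ for every pair $u,v$. On this event $w^{\tau^*}$ is
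an $\eps$-passage sparsifier, and its mean passage times are less than $3/2$ times
those of $G$. If $\tau^*<\tau_1$, then by right-continuity the weights would stay good on
an interval starting at $\tau^*$, contrary to its definition. So $\tau^*=\tau_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run \textsc{EstimateTimes} and then \textsc{Sample}. The running time and the
approximation follow from Lemma~\ref{lem:estimate} and Theorem~\ref{thm:sample}. The
expected number of edges is at most $64\lambda n\ln n=O(n\eps^{-2}\log^2n)$, and a Chernoff
bound gives the same order with high probability.
\end{proof}

\section{Lower bound via encoding}\label{sec:lower}

We now show that the size in Theorem~\ref{thm:upper} is optimal. The first
ingredient is a large family of small sets that polynomially many approximate
counting queries can tell apart. It is a random construction of the kind used for
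lower bounds on cover numbers of matrices \cite{ALS14}.

\begin{lemma}\label{lem:code}
Let $q$ be a sufficiently large prime, let $q^{-1/10}\le\eta\le1/8$, and let
$k=\lfloor\eta^{-2}\ln q/32\rfloor$. There are a family $\cA$ of at least $q^{k/5}$ subsets of
$\F_q$, each of size $k$, and a family $\cQ$ of at most $q^4$ nonempty subsets of $\F_q$,
with the following property. For all distinct $A,A'\in\cA$, some $Q\in\cQ$ satisfies
\[
 |A\cap Q|\ge k/2+\eta k\qquad\text{and}\qquad|A'\cap Q|\le k/2 .
\]
\end{lemma}
\begin{proof}
For large $q$ we have $k\le q^{1/4}$ and $\eta k\ge2$. Choose $\cA$ greedily so that any two
members share at most $k/2$ elements. Each choice excludes at most $2^kq^{k/2}$ of the
at least $(q/k)^k$ candidates, so $|\cA|\ge q^{k/5}$.

Fix distinct $A,A'\in\cA$. Let $a=|A\setminus A'|\ge k/2$ and
$j=\lceil a/2+\eta k+1/2\rceil$, so that $j\le a/2+2\eta k\le a$. A uniformly random
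$Q\subseteq\F_q$ works for this pair if it contains exactly $\lfloor(k-a)/2\rfloor$ elements of
$A\cap A'$, at most $a/2$ elements of $A'\setminus A$, and exactly $j$ elements of
$A\setminus A'$. These events are independent. The first two have probability at least
$1/(k+1)$ and $1/2$. By the standard entropy bound on binomial coefficients, the third
has probability
\[
 2^{-a}\binom aj\ge\frac{\exp(-4(j-a/2)^2/a)}{a+1}\ge\frac{e^{-32\eta^2k}}{k+1}\ge\frac1{q(k+1)} .
\]
So $Q$ works with probability at least $q^{-2}$. Among $q^4$ independent choices, none
works with probability at most $e^{-q^2}$. There are at most $4^q$ ordered pairs, so a
union bound finishes the proof. Empty sets can be discarded from $\cQ$.
\end{proof}

\paragraph{The hard graph.}
Let $\eps_0=10^{-5}$, let $n$ be sufficiently large, and let $n^{-1/200}\le\eps\le\eps_0$.
Choose a prime $q\in[n^{1/20},2n^{1/20}]$ and put
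\[
 B=21,\qquad t^*=3B-1,\qquad\eta=4000\,\eps,\qquad D=\lfloor\ln q/(8B)\rfloor .
\]
Take $k,\cA,\cQ$ from Lemma~\ref{lem:code}. Let $L=2^h$ satisfy $\ln^2n\le L<2\ln^2n$, and
let $N\in[n/10,n/5]$ be a multiple of $q^2L$. A \emph{link} is a path of $L$ edges of
rate $L/B$ whose interior vertices are new. Its length has mean $B$, and lies in
$[B-1/4,B+1/4]$ except with probability $e^{-\Omega(L)}$. The random graph $G$ has the
following parts.
\begin{itemize}
\item \emph{Ports.} There is one port for each element of $\F_q^2$. Each port is joined
by a link to a common hub vertex.
\item \emph{Targets.} For all $\alpha,\beta\in\F_q^2$ with $\beta\ne0$ and all $Q\in\cQ$, there is a
vertex $v_{\alpha,\beta,Q}$. It is joined by links to the ports $\alpha+i\beta$ with $i\in Q$.
\item \emph{Trees.} There are $N/L$ complete binary trees with $L$ leaves each, and
their edges have rate $D$. The trees are divided equally among the ports. The root of
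each tree is joined to its port by a link.
\item \emph{Sources.} There are $N$ source vertices, each with $D$ \emph{bundles}.
Independently for each bundle, choose a uniform \emph{codeword} $A\in\cA$ and a uniform
\emph{address} $(\alpha,\beta)\in\F_q^2\times\F_q^2$. For each $i\in A$, the bundle has an edge of
rate $1/k$ from its source to an independent uniform leaf of the trees of the port
$\alpha+i\beta$.
\end{itemize}
The graph is connected and has at most $4N+O(q^9L)\le n$ vertices. Only the bundle
edges are random, and we keep parallel edges separate. The sources and trees form
the \emph{core}. For every source $u$ and target $v$,
\begin{equation}\label{eq:diam}
 \mu_G(u,v)\le(1+h)/D+4B\le5B ,
\end{equation}
as we see by taking the shortest edge at $u$, climbing its tree, and going through
the hub.

We first show that the other bundles rarely interfere with a given one. Consider a
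bundle with source $u$ and address $(\alpha,\beta)$, where $\beta\ne0$. Call a leaf
\emph{marked} if its port lies on the line $\{\alpha+i\beta:i\in\F_q\}$. A \emph{stray path}
is a simple path in the core that starts at $u$ and whose last edge belongs to a
different bundle and ends at a marked leaf. We call a bundle \emph{clean} if
$\beta\ne0$ and, over the random lengths in $G$, a stray path of length at most $B$
exists with probability at most $q^{-1/4}$.

\begin{lemma}\label{lem:clean}
Each bundle is clean with probability at least $1-2q^{-1/4}$ over the choice of $G$.
\end{lemma}
\begin{proof}
Condition on all codewords, and on the address and edges of the given bundle. Assume
$\beta\ne0$, which fails with probability $q^{-2}$. Then a $1/q$ fraction of the leaves
are marked. For a uniform address $(\alpha',\beta')$ and $i\ne i'$, the ports $\alpha'+i\beta'$ and
$\alpha'+i'\beta'$ are independent and uniform. So any two edges at a source $u'\ne u$ end
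at independent uniform leaves. Different sources are independent.

Define the weight of a path as the product of its rates. After its first edge, a
stray path is a sequence of moves of two types. The first type follows a tree edge,
and has total weight at most $3D$ from any vertex. The second type goes from a leaf
$x$ to a leaf $x'$ through a source that has not been used before. For given $x$ and
$x'$, its expected total weight is at most $N(Dk)^2\cdot k^{-2}N^{-2}=D^2/N$. This sums
to $D^2$ over all $x'$, and to $D^2/q$ over the marked ones. The sources on a simple
path are distinct, so these expectations multiply.

Since $3D\cdot4D+D^2\le(4D)^2$, induction shows that the sequences of moves with $\ell$
edges from a given vertex have expected total weight at most $(4D)^\ell$. The edges at
$u$ have total weight $D$. Stray paths with one edge have expected total weight at
most $D/q$, and longer ones end with a move of the second type. So the stray paths
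with $\ell$ edges have expected total weight at most $(4D)^\ell/q$.

By Fact~\ref{fact:path}, the probability over both $G$ and the lengths that some stray
path has length at most $B$ is at most $e^{4DB}/q\le q^{-1/2}$. The lemma follows from
Markov's inequality.
\end{proof}

Next we show that passage times answer counting queries about a clean bundle. Let
$Y$ be the total length of a leaf-to-root path and two links. Since $h/D\to0$ and
$L\to\infty$, we have $\E|Y-2B|=o(1)$. Let $\pi$ be the distribution function of the sum of
$Y$ and an independent exponential variable of rate $1/k$, and define
\[
 \Phi(z)=\int_0^{t^*}(1-\pi(t))^z\,dt\qquad\text{for }z=0,1,\dots,k.
\]
The function $\Phi$ depends only on the parameters, and not on the random graph.

\begin{lemma}\label{lem:query}
We have $\Phi(z)-\Phi(z+1)\ge1/(16k)$ for $0\le z<k$. Moreover, suppose that a clean bundle
has source $u$, codeword $A$ and address $(\alpha,\beta)$. Let $Q\in\cQ$, $v=v_{\alpha,\beta,Q}$ and
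$z=|A\cap Q|$. Then
\begin{enumerate}
\item $|\E\min\{T_G(u,v),t^*\}-\Phi(z)|\le\eps$;
\item if $z\ge k/2$, then $\mu_G(u,v)\le\Phi(z)+10\eps_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\pi$ is $(1/k)$-Lipschitz and $\pi(0)=0$. For large $n$,
\[
 \pi(t^*)\ge\PP[Y\le2B+1]\,\big(1-e^{-(B-2)/k}\big)\ge1/k .
\]
So $\pi(t)\in[1/(2k),1/k]$ on a subinterval of $[0,t^*]$ of length at least $1/2$. On that
interval $\pi(1-\pi)^z\ge1/(8k)$, which proves the bound on $\Phi(z)-\Phi(z+1)$.

Each $i\in A\cap Q$ gives a \emph{direct route} from $u$ to $v$. It follows the bundle
edge for $i$, climbs to the root, and takes the links to the port $\alpha+i\beta$ and then
to $v$. These $z$ routes use different ports, so they are edge-disjoint. If $T^*$ is
the length of the shortest one, with $T^*=\infty$ when $z=0$, then
$\E\min\{T^*,t^*\}=\Phi(z)$.

Except with probability $2q^{-1/4}$, every link has length at least $B-1/4$ and no
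stray path has length at most $B$. On this event, consider a simple $u$--$v$ path of
length at most $t^*$. It cannot use three links, since $3(B-1/4)>t^*$. So it consists of
a core path of length at most $B$ from $u$ to a root, a link from that root to a port of
$v$, and a link to $v$. The last bundle edge on the core path enters the tree of that
root, and hence ends at a marked leaf. As there is no short stray path, this edge
belongs to the given bundle. It is then the first edge of the path, and the path is a
direct route. Thus $\min\{T_G(u,v),t^*\}=\min\{T^*,t^*\}$ on this event. The first claim
follows because $2t^*q^{-1/4}\le\eps$ for large $n$.

For the second claim, take the direct route whose bundle edge is shortest. Its length
is distributed as $\xi+Y$, where $\xi$ is exponential of rate $z/k\ge1/2$. Hence
\[
 \mu_G(u,v)-\Phi(z)\le\E(T^*-t^*)_+\le\E\big(\xi-(B-1)\big)_++\E|Y-2B|\le2e^{-10}+o(1),
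\]
which is less than $10\eps_0$.
\end{proof}

The last ingredient is that a sparse graph has a short description, however large or
small its weights are.

\begin{lemma}\label{lem:bits}
Let $H$ be a weighted graph with at most $m_H\le n^2$ edges whose vertex set contains
$V(G)$. There is a string of $O(m_H\log n)$ bits that determines $\E\min\{T_H(u,v),t\}$
up to an additive error $O(n^{-2})$, for all $u,v\in V(G)$ and all $t\le n$.
\end{lemma}
\begin{proof}
Write each length as a standard exponential variable divided by the rate. First delete
the edges of rate below $n^{-10}$. The probability that any of them has length at most
$n$ is at most $n^{-7}$, so the expectation changes by at most $n^{-6}$. Next lower all
rates above $n^{10}$ to $n^{10}$. This adds at most $n^{-8}$ to the expected total length
of all edges. Finally round each rate to a power of $1+n^{-3}$, which changes the
expectation by $O(n^{-2})$. Discard the isolated vertices outside $V(G)$. Each remaining
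edge is described by its endpoints and one of $O(n^3\log n)$ rates.
\end{proof}

We can now prove the lower bound.

\begin{theorem}[Theorem~\ref{thm:lowerinformal}, formal]\label{thm:lower}
Let $n$ be sufficiently large and $n^{-1/200}\le\eps\le\eps_0=10^{-5}$.
\begin{enumerate}
\item There is a connected weighted graph on at most $n$ vertices all of whose
$\eps$-passage sparsifiers have $\Omega(n\eps^{-2}\log^2n)$ edges.
\item There is a connected weighted graph $G$ on at most $n$ vertices such that every
weighted graph $H$ with $|\mu_H(u,v)-\mu_G(u,v)|\le\eps_0\,\mu_G(u,v)$ for all $u,v\in V(G)$ has
$\Omega(n\log^2n)$ edges.
\end{enumerate}
\end{theorem}
\begin{proof}
We prove both parts together, taking $\eps=\eps_0$ in the second. Suppose that every
outcome $G$ of the construction has a graph $H$ of the required kind with at most $m_H$
edges. We may assume $m_H\le n^2$. Fix one such $H$ for each $G$, and let $\Sigma$ be its
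string from Lemma~\ref{lem:bits}. We claim that $\Sigma$ and the address of a clean bundle
determine its codeword $A$.

Let $\phi$ be the midpoint of $\Phi(\lfloor k/2\rfloor)$ and $\Phi(\lceil k/2+\eta k\rceil)$. By
Lemma~\ref{lem:query}, these two values differ by at least $\eta/16=250\eps$. Therefore
\begin{equation}\label{eq:gap}
 \Phi(z)\ge\phi+125\eps\ \text{ if }z\le k/2,\qquad
 \Phi(z)\le\phi-125\eps\ \text{ if }z\ge k/2+\eta k .
\end{equation}
Let the bundle have source $u$ and address $(\alpha,\beta)$. For $Q\in\cQ$, let
$v=v_{\alpha,\beta,Q}$ and $z=|A\cap Q|$. We compute a number $f_Q$ from $\Sigma$ as follows.

In the first part, $f_Q$ is the estimate of $\E\min\{T_H(u,v),t^*\}$. By \eqref{eq:diam},
the Wasserstein error is at most $5B\eps=105\eps$. So Lemma~\ref{lem:query} gives
$|f_Q-\Phi(z)|\le107\eps$.

In the second part, $f_Q$ is the estimate of $\E\min\{T_H(u,v),n\}$. Since
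$\mu_H(u,v)=O(1)$, Lemma~\ref{lem:tail} applied to the component of $u$ shows that
$f_Q=\mu_H(u,v)+o(1)$. By \eqref{eq:diam}, $|f_Q-\mu_G(u,v)|\le106\eps$. So
Lemma~\ref{lem:query} gives $f_Q\ge\Phi(z)-107\eps$ always, and $f_Q\le\Phi(z)+116\eps$ when
$z\ge k/2$.

In both parts, \eqref{eq:gap} shows that $f_Q>\phi$ whenever $|A\cap Q|\le k/2$, and
$f_Q<\phi$ whenever $|A\cap Q|\ge k/2+\eta k$. By Lemma~\ref{lem:code}, $A$ is the only member
of $\cA$ for which both implications hold for all $Q$. This proves the claim.

The $ND$ codewords are uniform in $\cA$, and independent of each other and of the
addresses. So their entropy given the addresses is $ND\log_2|\cA|$. By
Lemma~\ref{lem:clean}, each codeword can be recovered from $\Sigma$ and the addresses with
probability $1-o(1)$. By Fano's inequality and subadditivity, their entropy given both
$\Sigma$ and the addresses is at most $ND(1+o(1)\cdot\log_2|\cA|)$. Hence the entropy of
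$\Sigma$ is at least
\[
 \tfrac12ND\log_2|\cA|=\Omega(NDk\log q)=\Omega(n\eps^{-2}\log^3n).
\]
Since $\Sigma$ has $O(m_H\log n)$ bits, we conclude that $m_H=\Omega(n\eps^{-2}\log^2n)$.
\end{proof}

\end{document}
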